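\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[left=3cm,right=3cm,top=4cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Leb}{\mathsf{Leb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Calder\'on--Zygmund estimates for optimal allocations]{Calder\'on--Zygmund estimates for optimal allocations of random measures}
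\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eta$ be a stationary, ergodic random measure on $\IR^d$. We show that if some equivariant coupling of the Lebesgue measure and $\eta$ has finite mean displacement, then the two measures are balanced by a factor allocation which is the gradient of a convex function. For every $1<q<\infty$, the $L^q$ norm of its displacement is the smallest possible up to a constant factor. The underlying inequality is a Calder\'on--Zygmund estimate for Brenier's map. We also show that the quadratic optimal allocation to a Poisson process in dimension $d\ge3$ has a tail of the best possible order $\exp(-cr^d)$. For the cost $|x-y|^p$, $p>1$, and two arbitrary random measures, we prove an $L^q$ estimate for all $q>p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\eta$ be a stationary, ergodic random measure of unit intensity on $\IR^d$, $d\ge2$. An equivariant random map $T$ with $T_\#\Leb=\eta$ is called an allocation balancing $\Leb$ and $\eta$. It is a factor if it is a function of $\eta$. The existence of such maps is well understood, even with a diffuse random measure in place of $\Leb$ \cite{LT21,HM23,KM23}. However, these existence theorems do not tell how far $T$ moves points or what its cells look like.

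For $q\ge1$, let $W_q(\eta)$ be the infimum of the $L^q$ norm of the displacement over all equivariant couplings of $\Leb$ and $\eta$. Call $T$ \emph{monotone} if it is the gradient of a convex function. If $\eta$ is a simple point process, the cells of a monotone allocation are convex sets of unit volume. Optimal transport provides the following result.

\begin{thm}[\cite{HS13,Hue16}]\label{thm:HS}
If $W_2(\eta)<\infty$, then the infimum defining $W_2(\eta)$ is attained by exactly one equivariant coupling. This coupling is induced by a monotone factor allocation.
\end{thm}

This theorem needs a second moment, and a second moment is all that it returns. Two questions remain. Do monotone allocations exist under weaker assumptions? And does one lose integrability by insisting on this particular allocation? Our main result answers both. Constants $c,C$ depend only on $d$ unless stated otherwise.

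\begin{thm}\label{thm:main}
Assume that $W_1(\eta)<\infty$. Then there is a monotone factor allocation $T$ balancing $\Leb$ and $\eta$ such that, for all $r>0$ and $1<q<\infty$,
\begin{equation}\label{eq:main}
\IP(|T(0)|>r)\le \frac{C}{r}\,W_1(\eta),\qquad
\IE\big[|T(0)|^q\big]^{1/q}\le C\frac{q^2}{q-1}\,W_q(\eta).
\end{equation}
Every monotone allocation $T'$ balancing $\Leb$ and $\eta$, factor or not, with $\IE|T'(0)|^s<\infty$ for some $s>\frac{2d}{2d+1}$, equals $T(\cdot+b)$ for a shift invariant random vector $b$.
\end{thm}

Thus a single allocation has a finite $q$-th moment as soon as any equivariant coupling has one. The first moment in the assumption cannot be replaced by a lower one, see Remark \ref{rem:plane}.

The estimate behind \eqref{eq:main} is deterministic. For every probability measure $\nu$ on the flat torus or on a cube, Brenier's map $T$ from the uniform measure to $\nu$ satisfies
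\[
\|T-\id\|_{L^q}\le C\frac{q^2}{q-1}\,\mathrm{Wass}_q(\Leb,\nu),\qquad 1<q<\infty,
\]
see Theorem \ref{thm:torus} and Remark \ref{rem:cube}. Brenier's polar factorization is a nonlinear version of the Helmholtz decomposition \cite{Bre91}, and this inequality is the nonlinear version of the boundedness of the Helmholtz projection on $L^q$. The same method determines the tail for the Poisson process.

\begin{thm}\label{thm:poisson}
Let $d\ge3$, let $\eta$ be the Poisson process of unit intensity, and let $T$ be the optimal allocation of Theorem \ref{thm:HS}. Then
\[
e^{-|B_1|r^d}\le \IP(|T(0)|>r)\le Ce^{-cr^d}\qquad\text{for all }r>0 .
\]
Under the Palm distribution, the upper bound also holds for the probability that the cell of the origin is not contained in $B_r$.
\end{thm}

For other powers, and for two arbitrary random measures, we obtain all moments above the exponent of the cost. We write $D_\pi$ for the displacement of a coupling $\pi$.

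\begin{thm}\label{thm:p}
Let $1<p<q<\infty$, and let $\xi,\eta$ be jointly stationary random measures of unit intensity. Let $\pi$ be an ergodic equivariant coupling of $\xi$ and $\eta$ whose support is a.s.\ cyclically monotone for the cost $|x-y|^p$. Then
\[
\|D_\pi\|_q\le C(d,p,q)\big(\|D_\pi\|_p+W_q(\xi)+W_q(\eta)\big).
\]
\end{thm}

If $\pi$ minimizes the mean $p$-cost, the first term on the right is bounded by the other two. For Poisson processes in $d\ge3$ all $W_q$ are finite \cite{HP05,HS13}. Hence the $p$-optimal allocations of \cite{HS13}, and the ergodic $p$-minimal matchings of finite mean cost studied in \cite{HJW22}, have moments of all orders. In the cube, Theorem \ref{thm:p} gives for all $p>1$ a $p\to q$ transfer estimate of the kind conjectured in \cite{DMT26}, see Corollary \ref{cor:cube}. We do not obtain sharp tails in the generality of Theorem \ref{thm:p}, and costs with $p\le1$ are not covered.

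The idea of the proof of Theorem \ref{thm:main} is as follows. On a torus, the displacement $D=T-\id$ is a gradient, and it solves $\dv D=1-\eta$ up to a term which is quadratic in $D$. The solution of the linear equation is the electric field of $\eta$, to which classical singular integral estimates apply. The quadratic term carries one derivative too many to be treated in the same way. We therefore tie the length scale to the level: to decide whether $|D(x)|>\lambda$, we average $D$ at a scale $K\lambda$. Below this scale $D$ is almost constant, by the Liouville theorem for the Monge--Amp\`ere equation. Above it, the quadratic errors add up to a small multiple of $\lambda$, unless displacements much larger than $\lambda$ are frequent near $x$. These large displacements enter only through a moment of order less than one, and their contribution can be absorbed. The outcome is a bound for the distribution function of $D$ by that of the electric field (Proposition \ref{prop:master}). Periodic approximation and a uniqueness theorem then yield the factor allocation.

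The interest in tails comes from shift couplings. The shift by $T(0)$ turns a point process into its Palm version, and all such shift couplings arise from equivariant couplings \cite{HP05}. For the Poisson process, the stable allocation has an infinite $d$-th moment \cite{HHP06}, the gravitational allocation has a rapidly decaying tail \cite{CPPR10}, and Mark\'o and Tim\'ar \cite{MT16} designed a factor allocation with tail $e^{-cr^d}$. By Theorem \ref{thm:poisson}, this tail is compatible with convex cells and minimal quadratic cost.

The closest earlier work is the large-scale regularity theory of Goldman, Huesmann and Otto \cite{GHO21}, its application to random points in \cite{GH22}, and its extension to $p$-costs by Koch \cite{Koc24}. That theory compares the displacement with the electric field when the measures are locally close to $\Leb$ in the Wasserstein distance belonging to the cost. From \cite{GHO21} we take the idea of summing quadratic linearization errors over dyadic scales. Lemma \ref{lem:local} is a qualitative relative of Koch's theorem, and the passage from it to Theorem \ref{thm:p} follows the scheme of Iwaniec \cite{Iwa83} and Caffarelli and Peral \cite{CP98}. To our knowledge, the inequalities \eqref{eq:main} and their deterministic version, existence under a first moment, and the exponent $d$ in Theorem \ref{thm:poisson} are new.

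\begin{rem}
In the setting of \cite{HM23}, let $\xi$ not charge $(d-1)$-rectifiable sets, and let $W_1(\xi),W_1(\eta)<\infty$. Let $\nabla\psi_\xi$ and $\nabla\psi_\eta$ be the allocations of Theorem \ref{thm:main}. The Legendre transform $\psi_\xi^*$ is differentiable $\xi$-a.e., so $\nabla\psi_\eta\circ\nabla\psi_\xi^*$ is a factor allocation balancing $\xi$ and $\eta$. For every $1<q<\infty$, its displacement has $L^q$ norm at most $C\frac{q^2}{q-1}(W_q(\xi)+W_q(\eta))$.
\end{rem}

\section{Setup and Preliminaries}\label{sec:setup}

As in \cite{HM23}, random measures, couplings and allocations are equivariant objects on a probability space carrying a measure preserving, ergodic flow of $\IR^d$. Let $\Lambda_1=[0,1)^d$. The displacement $D_\pi$ of an equivariant coupling $\pi$ of two random measures of unit intensity is a random vector with law
\[
\IP(D_\pi\in A)=\IE\,\pi\big(\{(x,y):x\in\Lambda_1,\ y-x\in A\}\big).
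\]
By the mass transport principle, $x\in\Lambda_1$ may be replaced by $y\in\Lambda_1$. We set $W_q(\eta)=\inf\|D_\pi\|_q$, where $\pi$ ranges over the equivariant couplings of $\Leb$ and $\eta$. Taking the conditional expectation of $\pi$ given $\eta$ does not change the law of $D_\pi$. Hence $W_q(\eta)$ depends only on the law of $\eta$.

A monotone map is a map $T=\nabla\psi$ with $\psi:\IR^d\to\IR$ convex. Where $\psi$ is not differentiable, $T(x)$ is the point of $\partial\psi(x)$ closest to $x$. We write
\[
D=T-\id,\qquad u=\psi-\tfrac12|\cdot|^2,
\]
so that $D=\nabla u$ a.e., and we call $T_\#\Leb$ the image of $T$. A \emph{stationary monotone map} is a random monotone map for which the field $D$ is stationary. It may live on any probability space and need not be ergodic.

Let $\cM f(x)=\sup_{r>0}\fint_{B_r(x)}|f|$. This operator is of weak type $(1,1)$ and bounded on $L^r$, $r>1$. By \cite{Wie39} the same holds for stationary fields, with $\IP$ in place of $\Leb$, and in particular for periodic functions. We also use the pointwise ergodic theorem for averages over balls.

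The following standard observation (cf.\ \cite{BJR07}) says that a long transport edge forces many others.

\begin{lem}\label{lem:thick}
For $p>1$ there is $\kappa=\kappa(p)\in(0,\frac14)$ with the following property. Suppose that
\begin{equation}\label{eq:mono}
|y-x|^p+|y'-x'|^p\le|y-x'|^p+|y'-x|^p ,
\end{equation}
and let $\ell=|y-x|$. If $|x'-\frac{x+y}2|\le2\kappa\ell$, then $|y'-x'|\ge\kappa\ell$.
\end{lem}

\begin{proof}
Otherwise $\ell>0$, and both $|y-x'|$ and $|y'-x|$ are at most $(\frac12+3\kappa)\ell$. Then \eqref{eq:mono} gives $1\le2(\frac12+3\kappa)^p$, which is false for small $\kappa$.
\end{proof}

Any two points on the graph of a monotone map satisfy \eqref{eq:mono} with $p=2$. Fix $s\in(\frac{2d}{2d+1},1)$ and put
\[
\beta=\frac d{d+s},\qquad\gamma=1-(2-s)\beta .
\]
The range of $s$ is chosen such that $(1-s)\beta<\gamma<1$. Constants may depend on $s$. Except in the uniqueness statement, we take $s$ to be a function of $d$.

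Fix a smooth radial probability density $\varphi$ with support in $B_1$, and let $\varphi_r=r^{-d}\varphi(\cdot/r)$. By Newton's theorem, the Newtonian potential $G$ with $\Delta G=\varphi_1-\varphi_2$ belongs to $C_c^\infty(B_2)$. The function $G_r=r^{2-d}G(\cdot/r)$ satisfies $\Delta G_r=\varphi_r-\varphi_{2r}$.

\begin{lem}[Linearization]\label{lem:lin}
Let $T$ be a monotone map with image $\eta$, and assume that
\begin{equation}\label{eq:A}
\fint_{B_r}|D|^s\le A\qquad\text{for all }r\ge1 .
\end{equation}
Then, with a constant $C_A$ depending also on $A$,
\begin{equation}\label{eq:growth}
|D(x)|\le C_A(1+|x|)^\beta\qquad\text{for all }x .
\end{equation}
Moreover, for $r\ge1$ and $|x|\le r$,
\begin{align}
\big|(\varphi_r-\varphi_{2r})*u(x)-G_r*(1-\eta)(x)\big|&\le C_A\,r^{1-\gamma},\label{eq:lin0}\\
\big|(\varphi_r-\varphi_{2r})*D(x)-\nabla G_r*(1-\eta)(x)\big|&\le C_A\,r^{-\gamma}.\label{eq:lin1}
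\end{align}
\end{lem}

\begin{proof}
Let $\ell=|D(x)|$. By Lemma \ref{lem:thick}, $|D|\ge\kappa\ell$ on a ball of radius $\kappa\ell$ inside $B_\ell(x)$. Hence $(\kappa\ell)^{d+s}\le A(1+|x|+\ell)^d$, which implies \eqref{eq:growth}. Consequently, for $r\ge1$ we have $B_{3r}\cup T^{-1}(B_{3r})\subset B_{C_Ar}$ and
\[
\int_{B_{C_Ar}}|D|^2\le \sup_{B_{C_Ar}}|D|^{2-s}\int_{B_{C_Ar}}|D|^s\le C_A'\,r^{d+1-\gamma}.
\]
For $f\in C_c^\infty(B_{3r})$ we have $\int f\,d\eta=\int f(a+D(a))\,da$. Taylor's formula therefore gives
\[
\Big|\int f\,d\eta-\int f-\int\nabla f\cdot\nabla u\Big|\le C_A'\|\nabla^2f\|_\infty\,r^{d+1-\gamma}.
\]
Choose $f=G_r(x-\cdot)$ and $f=\partial_iG_r(x-\cdot)$, and integrate by parts. In these two cases $\|\nabla^2f\|_\infty$ is at most $Cr^{-d}$ and $Cr^{-d-1}$, respectively.
\end{proof}

We also need the theorem of J\"orgens, Calabi and Pogorelov: a convex Aleksandrov solution of $\det\nabla^2w=1$ on $\IR^d$ is a quadratic polynomial \cite[Chapter 4]{Fig17}.

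\begin{lem}[Rigidity]\label{lem:rigid}
Given $A,K\ge1$, every sufficiently small $\delta>0$ has the following property. Let $T$ be a monotone map with image $\eta$ which satisfies \eqref{eq:A}. Suppose that there is a smooth vector field $E$ with
\[
\dv E=1-\varphi_\delta*\eta,\qquad\fint_{B_{1/\delta}}|E|\le\delta^{d+1}.
\]
Then $|D(x)-D(0)|\le\frac14$ for all $x\in B_{2K}$.
\end{lem}

\begin{proof}
Suppose that $\nabla\psi_n$, $\eta_n$, $E_n$ are counterexamples with $\delta_n\to0$, and normalize $\psi_n(0)=0$. By \eqref{eq:growth}, a subsequence of $(\psi_n)$ converges locally uniformly to a convex function $\psi$. Then $\nabla\psi_n\to\nabla\psi$ a.e., and $\nabla\psi$ satisfies \eqref{eq:growth} a.e. For $f\in C_c^\infty(\IR^d)$,
\[
\int(\varphi_{\delta_n}*f)(\nabla\psi_n)-\int f=\int\nabla f\cdot E_n\longrightarrow0,
\]
because $\int_{B_{1/\delta_n}}|E_n|\le C\delta_n$. By \eqref{eq:growth} and dominated convergence, $\int f(\nabla\psi)=\int f$. So $\nabla\psi$ preserves $\Leb$.

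The Legendre transform $\psi^*$ is finite, since $\psi$ is superlinear. For every Borel set $B$ we have $|\partial\psi^*(B)|=|\{\nabla\psi\in B\}|=|B|$. Thus $\psi^*$ is an entire Aleksandrov solution of $\det\nabla^2\psi^*=1$, and $\psi^*$ and $\psi$ are quadratic. The field $\nabla\psi-\id$ is then affine and sublinear, hence constant. Since $\psi$ is $C^1$, the subgradients of $\psi_n$ converge to $\nabla\psi$ locally uniformly. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We prove the inequalities for periodic measures in Subsection \ref{sec:periodic}, and uniqueness in Subsection \ref{sec:unique}. The two are combined in Subsection \ref{sec:general}. Theorem \ref{thm:poisson} is derived in Subsection \ref{sec:poisson}.

\subsection{Periodic measures}\label{sec:periodic}

Let $\eta$ be a deterministic $L\mathbb Z^d$-periodic measure with $\eta([0,L)^d)=L^d$. There is a unique monotone map $T$ with image $\eta$ for which $u$ is periodic. It is the optimal map for the quadratic cost on the torus \cite{CE99}. Its displacement $D$ is bounded and has mean zero. Let $m$ be the uniform probability measure on the torus. Let
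\[
E_r=\varphi_r*\nabla\Delta^{-1}(1-\eta)
\]
be the periodic electric field at scale $r$. No constant below depends on $L$.

\begin{prop}\label{prop:master}
There are $\sigma,\delta\in(0,1)$ and $C$, depending only on $d$, such that for all $\lambda>0$
\begin{equation}\label{eq:master}
m(|D|>2\lambda)\le C\int_1^\infty t^{\sigma-1}F(t\lambda)\,dt,
\end{equation}
where
\[
F(\lambda)=m\Big(\Big\{x:\fint_{B_{\lambda/\delta}(x)}|E_{\delta\lambda}|>\delta^{d+1}\lambda\Big\}\Big).
\]
\end{prop}

\begin{proof}
Let $\sigma=\frac{1+s}2$. Let $M\ge2$ be a constant, to be fixed at the end in terms of $d$ only. We claim that there is $\delta=\delta(d,M)$ such that $|D(x)|\le\lambda$ whenever
\begin{equation}\label{eq:good}
\cM\Big(\frac{|D|^s}{\lambda^s}\eins_{|D|>M\lambda}\Big)(x)\le1
\qquad\text{and}\qquad
\fint_{B_{\lambda/\delta}(x)}|E_{\delta\lambda}|\le\delta^{d+1}\lambda .
\end{equation}
By translation and scaling we may take $x=0$ and $\lambda=1$. The first condition gives \eqref{eq:A} with $A=1+M^s$. Let $K\ge1$, and sum \eqref{eq:lin1} over $r=2^jK$, $j\ge0$. We have $\nabla G_r*(1-\eta)=E_r-E_{2r}$, and both $\varphi_r*D$ and $E_r$ tend to zero as $r\to\infty$ by periodicity. Hence
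\[
|\varphi_K*D-E_K|\le C_AK^{-\gamma}\qquad\text{on }B_1 .
\]
Choose $K$ such that the right-hand side is at most $\frac14$. Then choose $\delta\le1/K$ so small that Lemma \ref{lem:rigid} applies and that the second condition in \eqref{eq:good} implies $|\varphi_K*E_\delta(0)|\le\frac14$. Since $\varphi_\delta*E_K=\varphi_K*E_\delta$, we get
\[
|D(0)|\le\tfrac14+|\varphi_\delta*\varphi_K*D(0)|\le\tfrac12+|\varphi_K*E_\delta(0)|\le\tfrac34 .
\]
This proves the claim. With the weak maximal inequality, it gives for all $t>0$
\[
m(|D|>t)\le F(t)+C_0\,t^{-s}\int_{|D|>Mt}|D|^s\,dm ,
\]
where $C_0$ depends only on $d$. Multiply by $\sigma t^{\sigma-1}$ and integrate over $t>\lambda$. This yields
\[
(1-2^{-\sigma})\int_{|D|>2\lambda}|D|^\sigma dm
\le\int_\lambda^\infty\sigma t^{\sigma-1}F(t)\,dt
+\frac{C_0\,\sigma}{\sigma-s}M^{s-\sigma}\int_{|D|>M\lambda}|D|^\sigma dm .
\]
For $M$ large, the last term is at most half of the left-hand side, which is finite. Now \eqref{eq:master} follows from Markov's inequality.
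\end{proof}

Let $\mathcal P=\nabla\Delta^{-1}\dv$ be the Helmholtz projection on the torus. It is of weak type $(1,1)$, and its norm on $L^n(m)$ is at most $Cn$ for $n\ge2$ \cite{CZ54,Ste70}. By scaling, these bounds do not depend on $L$.

\begin{thm}\label{thm:torus}
Let $\pi$ be any periodic coupling of $\Leb$ and $\eta$. Let $X$ have the law of $y-x$ under $L^{-d}\pi$ restricted to $x\in[0,L)^d$. Then, for $\lambda>0$ and $1<q<\infty$,
\[
m(|D|>\lambda)\le\frac C\lambda\,\IE|X|,\qquad\|D\|_{L^q(m)}\le C\frac{q^2}{q-1}\,\|X\|_q .
\]
\end{thm}

\begin{proof}
We may assume that $\IE|X|<\infty$. We first show that, for $n\ge2$ and $0<a\le\lambda$,
\begin{equation}\label{eq:F}
F(\lambda)\le\Big(\frac{C_1n}\lambda\Big)^n\IE\big[|X|^n\eins_{|X|\le a}\big]+\frac{C_1}\lambda\,\IE\big[|X|\eins_{|X|>a}\big],
\end{equation}
with $C_1=C_1(d)\ge1$. The vector measure
\[
j=\int\int_0^1(y-x)\,\delta_{x+t(y-x)}\,dt\,\pi(dx,dy)
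\]
satisfies $\dv j=1-\eta$. Split $j=j'+j''$ according to $|y-x|\le a$ and $|y-x|>a$. Then $E_{\delta\lambda}=E'+E''$ with $E'=\mathcal P(\varphi_{\delta\lambda}*j')$ and $E''=\mathcal P(\varphi_{\delta\lambda}*j'')$.

Let $g$ be the density of the first marginal of $|y-x|\eins_{|y-x|\le a}\,\pi$. Since $a\le\lambda$, we have $|\varphi_{\delta\lambda}*j'|(x)\le C\fint_{B_{2\lambda}(x)}g$. Jensen's inequality gives $\|E'\|_{L^n(m)}\le Cn\|X\eins_{|X|\le a}\|_n$, and the same bound for the ball averages of $|E'|$. Markov's inequality produces the first term in \eqref{eq:F}.

Next, $j''$ has mass at most $J=\IE[|X|\eins_{|X|>a}]$ per unit volume. Therefore $m(|E''|>t)\le CJ/t$. The kernel $\nabla^3\Delta^{-1}\varphi$ on $\IR^d$ is smooth and of order $|x|^{-d-1}$ at infinity, hence integrable. So $\|\nabla E''\|_{L^1(m)}\le CJ/\lambda$. Now
\[
\fint_{B_{\lambda/\delta}(x)}|E''|\le|E''(x)|+\fint_{B_{\lambda/\delta}}|E''(x+z)-E''(x)|\,dz,
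\]
and the last term has $L^1(m)$ norm at most $CJ$. This produces the second term in \eqref{eq:F}.

With $n=2$ and $a=\lambda$, \eqref{eq:F} gives $F(\lambda)\le C\,\IE|X|/\lambda$. Since $\sigma<1$, the first assertion follows from \eqref{eq:master}. With $n=2q$ and $a=\lambda/(C_1n)$, Fubini's theorem gives
\[
\int_0^\infty q\lambda^{q-1}F(\lambda)\,d\lambda\le(2C_1q)^q\Big(1+\frac q{q-1}\Big)\IE|X|^q .
\]
By \eqref{eq:master}, $\|D\|_{L^q(m)}^q$ is at most $2^qC/(q-\sigma)$ times this integral. This proves the second assertion.
\end{proof}

\begin{rem}\label{rem:cube}
A coupling on $[0,1]^d$ extends to a $2\mathbb Z^d$-periodic coupling by successive reflections in the faces. The folding map $\IR^d\to[0,1]^d$ does not increase distances, and it preserves the lengths of the reflected pairs. Hence cyclical monotonicity for $|x-y|^p$ is inherited by the extension. Brenier's map from the uniform measure on the cube extends in this way to a monotone map whose displacement is periodic and, by symmetry, has mean zero. So Theorem \ref{thm:torus} also holds on cubes.
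\end{rem}

\subsection{Uniqueness}\label{sec:unique}

The usual uniqueness proof compares mean costs, which may be infinite here. We use instead that the electric field cancels in the difference of two solutions.

\begin{prop}\label{prop:unique}
Let $T_1,T_2$ be jointly stationary monotone maps which a.s.\ have the same image. Assume that $\IE|D_i(0)|^s<\infty$ for $i=1,2$. Then a.s.\ $T_2=T_1(\cdot+b)$ for a shift invariant random vector $b$.
\end{prop}

\begin{proof}
The vector $b$ will be given by an invariant formula, so by ergodic decomposition we may assume that the pair is ergodic. The stationary field
\[
Z(x)=\sup_{r\ge1}\fint_{B_r(x)}\big(|D_1|^s+|D_2|^s\big)
\]
is a.s.\ finite. Let $h=\psi_1-\psi_2=u_1-u_2$. Apply Lemma \ref{lem:lin} to both maps, centred at $x$, and subtract. If $Z(x)\le A$, $r\ge1$ and $|y-x|\le r$, then
\begin{equation}\label{eq:diff}
|(\varphi_r-\varphi_{2r})*h(y)|\le C_Ar^{1-\gamma},\qquad|(\varphi_r-\varphi_{2r})*\nabla h(y)|\le C_Ar^{-\gamma}.
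\end{equation}
From now on $R$ ranges over the powers of $2$, and $C'$ denotes finite random constants which do not depend on $R$.

\emph{Step 1: the shift.} By \eqref{eq:diff}, $\varphi_R*\nabla h(y)$ converges as $R\to\infty$. By \eqref{eq:growth}, $|\nabla\varphi_R*D_i|\le C'R^{\beta-1}$ on $B_R$, so the limit does not depend on $y$. It is thus a constant, which we call $-b$. Replacing $T_1$ by $T_1(\cdot+b)$ preserves the image and changes $D_1$ into $D_1(\cdot+b)+b$. We may therefore assume that the limit is zero, and we have to prove $T_1=T_2$.

Summing the second bound in \eqref{eq:diff} over $r\ge R$ gives $|\nabla\varphi_R*h|\le C'R^{-\gamma}$ on $B_R$. Next, sum the first bound over $1\le r<R$, and use \eqref{eq:growth} to compare $h(x)$ with $\varphi_1*h(x)$. With $h_R=\varphi_R*h(0)$, we obtain for every fixed $A$
\begin{equation}\label{eq:osc}
|h(x)-h_R|\le C'R^{1-\gamma}\qquad\text{for all }x\in B_R\text{ with }Z(x)\le A .
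\end{equation}

\emph{Step 2: conservation of mass.} The Legendre transforms $\psi_i^*$ are finite by \eqref{eq:growth}. Put $w=\psi_2^*-\psi_1^*$ and
\[
g_1(x)=\psi_2(x)+\psi_2^*(T_1x)-x\cdot T_1x,\qquad
g_2(x)=\psi_1(x)+\psi_1^*(T_2x)-x\cdot T_2x .
\]
These fields are nonnegative and stationary. If $g_1(x)=0$ and $\psi_2$ is differentiable at $x$, then $T_1x=T_2x$. Since $\psi_i(x)+\psi_i^*(T_ix)=x\cdot T_ix$, we have
\[
w(T_1x)=h(x)+g_1(x),\qquad w(T_2x)=h(x)-g_2(x).
\]
Fix $A$ and let $S=\{Z\le A,\ 1/A\le g_1+g_2\le A\}$. Let $H=C'R^{1-\gamma}+A$, with $C'$ from \eqref{eq:osc}, and let
\[
\chi(t)=\max\{-H,\min\{t-h_R,H\}\}.
\]
Then $\chi(w(T_1x))-\chi(w(T_2x))$ is nonnegative everywhere, and at least $1/A$ on $S\cap B_R$. Let $\zeta\ge0$ be $1/R$-Lipschitz, equal to one on $B_{2R}$ and to zero outside $B_{3R}$. The two maps have the same image, so $\int(\zeta\cdot\chi\circ w)(T_1x)\,dx=\int(\zeta\cdot\chi\circ w)(T_2x)\,dx$. That is,
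\[
\int\zeta(T_1x)\big[\chi(w(T_1x))-\chi(w(T_2x))\big]dx=\int\big[\zeta(T_2x)-\zeta(T_1x)\big]\chi(w(T_2x))\,dx .
\]
For large $R$, \eqref{eq:growth} shows that $T_i(B_R)\subset B_{2R}$ and $T_i^{-1}(B_{3R})\subset B_{4R}$. Hence
\[
\frac{|S\cap B_R|}A\le\frac HR\int_{B_{4R}}\big(|D_1|+|D_2|\big)\le C'R^{\,d-\gamma+(1-s)\beta}=o(R^d).
\]
By the ergodic theorem, $\IP(0\in S)=0$. Since $A$ was arbitrary, $g_1=g_2=0$ a.e., and $T_1=T_2$.
\end{proof}

\subsection{General case}\label{sec:general}

\begin{lem}\label{lem:compact}
Let $T_n$ be stationary monotone maps whose images converge in law to $\eta$, and assume that $\sup_n\IE|D_n(0)|^s<\infty$. Then there is a stationary monotone map $T'$ whose image has the law of $\eta$, such that $D_n(0)\to D'(0)$ in law along a subsequence.
\end{lem}

\begin{proof}
The random measures $\pi_n=(\id,T_n)_\#\Leb$ are tight for the vague topology. By the mass transport principle, for a bounded set $B$ both
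\[
\IE\,\pi_n(x\in B,\ |y-x|>R)\qquad\text{and}\qquad\IE\,\pi_n(y\in B,\ |y-x|>R)
\]
equal $|B|\,\IP(|D_n(0)|>R)$. This tends to zero as $R\to\infty$, uniformly in $n$. Hence a subsequence of $(\pi_n)$ converges in law, jointly with both marginals, to a stationary coupling $\pi'$ of $\Leb$ and a copy of $\eta$. The laws of the displacements converge as well. Cyclical monotonicity of the support passes to vague limits. By Rockafellar's theorem, $\pi'$ is concentrated on the subdifferential of a convex function. This function is finite everywhere, and $\pi'$ is induced by its gradient, because the first marginal is $\Leb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: existence on a larger space.} Let $\pi$ be an equivariant coupling of $\Leb$ and $\eta$ with $\IE|D_\pi|<\infty$, and let $Q_L=[0,L)^d$. Restrict $\pi$ to $Q_L\times\IR^d$ and extend it periodically. This gives a periodic coupling of $\Leb$ and a periodic measure $\eta_L$. The expected total variation of $\eta_L-\eta$ in $Q_L$ is at most
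\[
\IE\,\pi(Q_L\times Q_L^c)+\IE\,\pi(Q_L^c\times Q_L)=o(L^d).
\]
So after a shift by an independent uniform point of $Q_L$, the measure $\eta_L$ is stationary and converges in law to $\eta$. The periodic monotone map with this image is stationary too. Apply Theorem \ref{thm:torus} to each realization, take expectations, and use Lemma \ref{lem:compact}. We obtain a stationary monotone map $T'$ whose image has the law of $\eta$, and which satisfies
\begin{equation}\label{eq:weaksol}
\IP(|D'(0)|>r)\le\frac Cr\,\IE|D_\pi|,\qquad\|D'(0)\|_q\le C\frac{q^2}{q-1}\|D_\pi\|_q .
\end{equation}
In particular, $\IE|D'(0)|^s<\infty$.

\emph{Step 2: the factor property.} Since $\eta$ is ergodic, in almost every ergodic component of the law of $T'$ the image still has the law of $\eta$. Fix such a component with a finite $s$-th moment. Let $T_1,T_2$ have this law, have the same image, and be conditionally independent given the image. They are jointly stationary, so $T_2=T_1(\cdot+b)$ by Proposition \ref{prop:unique}.

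Conditioning on the invariant $\sigma$-algebra of the pair fixes $b$. By ergodicity, it changes neither the law of $T_1$ nor that of $T_2$. Since $D_2(0)=D_1(b)+b$, the law of $D_1(0)$ is invariant under translation by $b$. This forces $b=0$. Two conditionally independent copies thus coincide, so $T_1$ is a.s.\ a function of its image. This function can be chosen strictly equivariant on an invariant set of full measure \cite[Proposition B.5]{Zim84}. Evaluating it at $\eta$ gives a monotone factor allocation $T$. After a deterministic shift of the argument, zero is a median of each coordinate of $D(0)=T(0)$.

\emph{Step 3: the bounds.} Let $T'$ be any stationary monotone map with a finite $s$-th moment whose image has the law of $\eta$. Evaluate the factor $T$ at this image. By Proposition \ref{prop:unique}, $T'=T(\cdot+b)$ with $b$ invariant. This is the uniqueness assertion.

Given $b$, the vector $D'(0)$ has the law of $D(0)+b$. If a real random variable $Y$ has median zero, then $\IP(\pm Y>2r)\le2\IP(|Y+a|>r)$ for every constant $a$. Hence
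\begin{equation}\label{eq:compare}
\IP\big(|D(0)|>2\sqrt d\,r\big)\le4d\,\IP(|D'(0)|>r)\qquad\text{for all }r>0 .
\end{equation}
Combine this with \eqref{eq:weaksol} and take the infimum over $\pi$ to obtain \eqref{eq:main}.
\end{proof}

\subsection{The Poisson process}\label{sec:poisson}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
The lower bound is the probability that $\eta(B_r)=0$. For the upper bound, let $L$ be an integer. Let $\eta_L$ be the periodic extension of $N=L^d$ independent uniform points $X_i$ of $Q_L$. Then $E_r(x)=\sum_iK_r(x-X_i)$, where the periodic kernel $K_r$ has mean zero. For $k\in L^{-1}\mathbb Z^d\setminus\{0\}$, its Fourier coefficient has modulus $L^{-d}|\hat\varphi(rk)|/(2\pi|k|)$. Since $\hat\varphi$ decays rapidly and $d\ge3$, comparing sums with integrals gives
\[
\|K_r\|_\infty\le Cr^{1-d},\qquad\int_{Q_L}|K_r|^2\le Cr^{2-d},
\]
uniformly in $L$. Bernstein's bound, applied to each coordinate, yields
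\[
\IE\,e^{\tau|E_r(x)|}\le2d\,\exp(C\tau^2r^{2-d})\qquad\text{for }0\le\tau\le r^{d-1}.
\]
By Jensen's inequality, the same holds for ball averages of $|E_r|$. Take $r=\delta\lambda$, and let $\tau$ be a small multiple of $r^{d-1}$. Then $\IE F(\lambda)\le2d\,e^{-c\lambda^d}$. By Proposition \ref{prop:master}, the periodic monotone map with image $\eta_L$ satisfies
\begin{equation}\label{eq:torustail}
\IP(|D_L(0)|>r)\le Ce^{-cr^d},
\end{equation}
uniformly in $L$. These maps are stationary, and $\eta_L$ converges in law to the Poisson process. By Lemma \ref{lem:compact} and \eqref{eq:compare}, the allocation of Theorem \ref{thm:main} has the same tail, with other constants. The optimal allocation is monotone and has a finite second moment. So it differs from that allocation by a constant shift, and the upper bound follows.

Under the Palm distribution $\IP^0$, the cell of the origin is, up to a null set, a compact convex set of volume one. The probability $\IP(|T(0)|>r)$ equals the expected volume of the part of this cell outside $B_r$. Suppose that the point of the cell farthest from the origin has norm larger than $2r$. Shrinking the cell by the factor $\frac14$ towards this point gives a subset outside $B_r$. Hence this event has $\IP^0$-probability at most $4^d\,\IP(|T(0)|>r)$.
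\end{proof}

\begin{rem}\label{rem:plane}
The planar Poisson process $\eta$ has an equivariant coupling with $\Leb$ with finite moments of all orders less than one \cite{HS13}. However, no stationary monotone map with image $\eta$ has a finite $s$-th moment. (For matchings of two Poisson processes, nonexistence is proved in \cite{HMO23}.)

Indeed, suppose that there is such a map. Sum \eqref{eq:lin1} over $r=1,2,4,\dots,R$, once centred at $x$ and once at $0$, subtract, and let $R\to\infty$. Since $|\nabla\varphi_R*D|\le C'R^{\beta-1}$ on $B_R$, we find that
\[
V_x=\int\big[\nabla\Delta^{-1}\varphi(x-y)-\nabla\Delta^{-1}\varphi(-y)\big]\,(\Leb-\eta)(dy)
\]
differs from $\varphi*D(x)-\varphi*D(0)$ by an error which is tight in $x$. By stationarity, the family $(V_x)_x$ is tight. But the integrand is uniformly bounded, and its squared $L^2$ norm is of order $\log|x|$. This contradicts the central limit theorem for Poisson integrals.
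\end{rem}

\section{Proof of Theorem \ref{thm:p}}

In this section $c(x)=|x|^p/p$, constants may depend on $p$, and $p'=p/(p-1)$. We assume that the right-hand side in Theorem \ref{thm:p} is finite. There is no linear equation to compare with globally, so we compare locally with $p'$-harmonic functions.

\subsection{A local estimate}

Fix equivariant couplings of $\Leb$ with $\xi$ and with $\eta$, whose displacements $X$ and $Y$ have finite $q$-th moments. Glue them to $\pi$, conditionally independently. This gives an equivariant measure $\Pi$ on quadruples $(z,x,y,z')$. The pair $(x,y)$ has marginal $\pi$, and $(z,x)$ and $(z',y)$ have the two chosen couplings as marginals. In particular, both $z$ and $z'$ have marginal $\Leb$. We now write
\[
D=y-x,\qquad e=|x-z|+|y-z'|,
\]
and we take probabilities and moments of $D$ and $e$ under $\IE\,\Pi(z\in\Lambda_1,\,\cdot\,)$. By the mass transport principle, $D$ has the law of $D_\pi$ and $\|e\|_q\le\|X\|_q+\|Y\|_q$. Let $g$ be the sum of the densities of the $z$-marginal and the $z'$-marginal of $e^p\,\Pi$. By Jensen's inequality, $\|g(0)\|_{q/p}\le2\|e\|_q^p$.

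Let $\Gamma\supset\supp\pi$ be the set of all pairs $(x,y)$ which satisfy \eqref{eq:mono} with every $(x',y')\in\supp\pi$. Define the stationary field
\[
\rho(z)=\sup\{|y-x|:(x,y)\in\Gamma,\ |z-x|\le|y-x|\},
\]
with $\sup\emptyset=0$. It has the following two properties.
\begin{enumerate}[(a)]
\item $|D|\le\max\{\rho(z),e\}$ for $\Pi$-a.e.\ quadruple.
\item If $\rho(z_0)>t$, then for some $\ell>t$ the point $z_0$ lies in a closed ball of radius $\ell$ on which $\rho\ge\ell$. This ball contains a ball $B'$ of radius $\kappa\ell$ such that $|D|+e\ge\kappa\ell$ for $\Pi$-a.e.\ quadruple with $z\in B'$.
\end{enumerate}
Property (a) is immediate. In (b), centre $B'$ at the midpoint of a pair in $\Gamma$ of length $\ell$. If $z\in B'$ and $e<\kappa\ell$, then $x$ is within $2\kappa\ell$ of this midpoint, and Lemma \ref{lem:thick} applies.

By (b), on $\{\rho>t\}$ the maximal function of the density of the $z$-marginal of $\eins_{|D|+e\ge\kappa t}\Pi$ is bounded below by a positive constant. Hence
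\begin{equation}\label{eq:rho}
\IP(\rho(0)>t)\le C\,\IP(|D|+e\ge\kappa t),\qquad\text{and so}\qquad\|\rho(0)\|_p\le C(\|D\|_p+\|e\|_p).
\end{equation}

The cyclically monotone set $\supp\pi$ is contained in the $c$-superdifferential of a $c$-concave function $v$, that is, in the set of pairs $(x,y)$ with
\begin{equation}\label{eq:kant}
v(a)\le v(x)+c(y-a)-c(y-x)\qquad\text{for all }a\in\IR^d .
\end{equation}
A $c$-concave function is locally Lipschitz, with a.e.\ nonempty $c$-superdifferential, in the interior of the convex hull of the set where it is finite. For these facts see \cite[Sections 2 and 3]{GM96}. Here that interior is a.s.\ all of $\IR^d$, because $\xi$ charges every half-space. Every pair satisfying \eqref{eq:kant} lies in $\Gamma$. So for a.e.\ $z$ there is $\hat y$ with $|\hat y-z|\le\rho(z)$ such that $(z,\hat y)$ satisfies \eqref{eq:kant}. It follows that
\begin{equation}\label{eq:semi}
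|\nabla v(z)|\le\rho(z)^{p-1},\qquad v(x)\le v(z)+|x-z|\big(\rho(z)+|x-z|\big)^{p-1}\quad\text{for all }x .
\end{equation}

The next lemma is deterministic. It applies to all $(\Pi,g,\rho,v)$ with the above pathwise properties, a class which is preserved by translations and dilations.

\begin{lem}\label{lem:local}
There is $C_2=C_2(d,p)$ such that for every $\tau>0$ the following holds for all small $\epsilon>0$. If $0<\lambda\le\epsilon$ and
\[
\fint_{B_r}\rho^p\le\lambda^p,\qquad\fint_{B_r}g\le(\epsilon\lambda)^p\qquad\text{for all }r\ge1,
\]
then $\int_{B_1}(\rho-C_2\lambda)_+^p\le\tau\lambda^p$.
\end{lem}

\begin{proof}
Consider a sequence satisfying the hypotheses with $\epsilon\to0$, and omit its index. It suffices to show that the integral is $o(\lambda^p)$ along a subsequence.

\emph{Step 1: compactness.} A ball as in (b) satisfies $\ell^{p+d}\le C\lambda^p(1+|z_0|+\ell)^d$. Therefore
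\begin{equation}\label{eq:small}
\rho(z)\le C\lambda^{p/(p+d)}(1+|z|).
\end{equation}
In particular, $D\to0$ uniformly on the quadruples for which $x$ or $y$ lies in a fixed ball. Let $\cG=\{z\in B_4,\ e\le\frac14\}$. A quadruple outside $\cG$ with $z\in B_4$ or $z'\in B_{13/4}$ must then have $e>\frac14$. So these quadruples have total mass at most $4^p\int_{B_4}g=o(\lambda^p)$.

Let $V=D/\lambda$. By (a), $V$ is bounded in $L^p(\Pi|_\cG)$, while $e/\lambda\to0$ in this space. Along a subsequence, the density of the $z$-marginal of $V\eins_\cG\Pi$ converges weakly in $L^p(B_4)$ to a field $J$ with $\|J\|_{L^p(B_4)}\le C$. Normalize $v$ to have mean zero on $B_5$. By \eqref{eq:semi} and \eqref{eq:small}, $\sup_{B_5}|v|\to0$, and $\lambda^{1-p}v$ is bounded in $W^{1,p'}(B_5)$. We may assume that $\lambda^{1-p}v\to\Phi$ in $L^{p'}(B_5)$.

For $f\in C_c^\infty(B_3)$ we have $\int(f(z')-f(z))\,d\Pi=0$. On $\cG$, the integrand equals $\nabla f(z)\cdot D+O(e+|D|^2)$. Dividing by $\lambda$ and passing to the limit gives $\dv J=0$ in $B_3$.

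\emph{Step 2: a comparison inequality.} Let $H$ be a smooth, compactly supported, divergence-free field. Let $z''$ be the image of $z'$ under the flow of $-H$ at time $\lambda$. Then $z''$ also has marginal $\Leb$, and
\[
y-z''=\lambda H(z')+O(e+\lambda^2),\qquad z''-z=D-\lambda H(z')+O(e+\lambda^2).
\]
By \eqref{eq:kant} with $a=z''$ and by \eqref{eq:semi},
\begin{equation}\label{eq:pointwise}
c(D)-c(y-z'')\le v(z)-v(z'')+e\,(\rho(z)+e)^{p-1}.
\end{equation}
By H\"older's inequality, the integral of the last term over $\cG$ is $o(\lambda^p)$.

Fix $\zeta\in C_c^\infty(B_{5/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. The integral of $(\zeta v)(z)-(\zeta v)(z'')$ with respect to $\Pi$ vanishes. By Step 1, the complement of $\cG$ contributes $o(\lambda^p)$ to it. Hence
\[
\int_\cG\zeta(z)\big(v(z)-v(z'')\big)\,d\Pi=\int_\cG\big(\zeta(z'')-\zeta(z)\big)\,v(z'')\,d\Pi+o(\lambda^p).
\]
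On $\cG$, both $z'-z$ and $z''-z$ tend to zero in measure, and the marginals of $z$ and $z''$ are bounded by $\Leb$. Therefore
\begin{align*}
\lambda^{-1}\big(\zeta(z'')-\zeta(z)\big)-\nabla\zeta(z)\cdot(V-H(z))&\to0\quad\text{in }L^p(\Pi|_\cG),\\
\lambda^{1-p}v(z'')-\Phi(z)&\to0\quad\text{in }L^{p'}(\Pi|_\cG).
\end{align*}
For the second statement, approximate $\Phi$ by continuous functions. Multiplying \eqref{eq:pointwise} by $\lambda^{-p}\zeta(z)$ and integrating over $\cG$, we arrive at
\begin{equation}\label{eq:limit}
\limsup\int_\cG\zeta(z)\,c(V)\,d\Pi\le\int\zeta\,c(H)+\int\Phi\,\nabla\zeta\cdot(J-H).
\end{equation}
Every divergence-free field in $L^p(B_3)$ is a limit in $L^p(B_{5/2})$ of fields $H$ as above: mollify it, write it as the divergence of an antisymmetric matrix field, and cut this matrix field off. So \eqref{eq:limit} holds for all divergence-free $H\in L^p(B_3)$.

\emph{Step 3: conclusion.} Take $H=J$ in \eqref{eq:limit} and use the weak convergence from Step 1. This gives
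\[
\limsup\int_\cG\zeta(z)\big[c(V)-c(J(z))-\nabla c(J(z))\cdot(V-J(z))\big]d\Pi\le0 .
\]
The bracket is at least a positive constant times $(|V|+|J(z)|)^{p-2}|V-J(z)|^2$. It follows, using H\"older's inequality if $p<2$, that $V-J(z)\to0$ in $L^p$ on $\cG\cap\{z\in B_2\}$. It also follows that the left-hand side of \eqref{eq:limit} equals $\int\zeta\,c(J)$.

Now take $H=J+H'$, where $H'\in C_c^\infty(B_2)$ is divergence-free. Since $\nabla\zeta\cdot H'=0$, we get $\int\zeta\,c(J)\le\int\zeta\,c(J+H')$. So $\nabla c(J)$ is orthogonal to all such $H'$, and $\nabla c(J)=\nabla w$ on $B_2$ for some $w\in W^{1,p'}(B_2)$. As $J=|\nabla w|^{p'-2}\nabla w$ is divergence-free, $w$ is $p'$-harmonic. The interior estimate $\sup_{B_{3/2}}|\nabla w|^{p'}\le C\int_{B_2}|\nabla w|^{p'}$ of \cite{DiB83} gives $|J|\le C_3$ on $B_{3/2}$, with $C_3=C_3(d,p)$. Consequently,
\[
\int_{z\in B_{3/2}}(|D|+e)^p\,\eins_{|D|+e\ge(C_3+1)\lambda}\,d\Pi=o(\lambda^p).
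\]
Here the quadruples outside $\cG$ are negligible, because they satisfy $|D|\le e$ by (a) and \eqref{eq:small}. Finally, (b), \eqref{eq:small} and the weak maximal inequality give
\[
|B_1\cap\{\rho>t\}|\le C\,\Pi\big(z\in B_{3/2},\ |D|+e\ge\kappa t\big).
\]
Integrating this against $t^{p-1}dt$ over $t>C_2\lambda$, with $C_2=(C_3+1)/\kappa$, completes the proof.
\end{proof}

\subsection{Level sets}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Let $K=2^{d+1}$, and fix $A=A(d,p)$ with $A^p\ge2^dK$ and $A\ge(C_2+1)K^{1/p}$. Given $\tau>0$, take $\epsilon\le2^{-d}$ as in Lemma \ref{lem:local}. Let $\lambda_0=\|\rho(0)\|_p$, which we may assume to be positive. For $\lambda\ge\lambda_0$ set
\[
U_\lambda=\Big\{z:\fint_{B_r(z)}\rho^p>\lambda^p\text{ for some }r\ge\lambda/\epsilon\Big\},\qquad
N_\lambda=\{\cM g>(\epsilon\lambda)^p\}.
\]
By (b), $\{\rho>\lambda/\epsilon\}\subset U_\lambda$. We claim that, with $C$ independent of $\tau$,
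\begin{equation}\label{eq:goodlambda}
\IP(0\in U_{A\lambda})\le C\tau\,\IP(0\in U_\lambda)+\IP(0\in N_\lambda).
\end{equation}

For $z\in U_{A\lambda}\setminus N_\lambda$, let $R(z)$ be the largest $r$ with $\fint_{B_r(z)}\rho^p\ge K\lambda^p$. It exists by the ergodic theorem, and $R(z)\ge A\lambda/\epsilon$. Comparing averages over nested balls, we see that $B_{R(z)}(z)\subset U_\lambda$. For large $L$ we have $R(z)\le L$ for all such $z\in B_L$. Otherwise the average of $\rho^p$ over $B_{2R(z)}$ would be at least $2\lambda^p$, contradicting the ergodic theorem. By Vitali's lemma there are disjoint balls $B^i=B_{R(z_i)}(z_i)\subset U_\lambda\cap B_{2L}$ such that the concentric balls $5B^i$ cover $B_L\cap U_{A\lambda}\setminus N_\lambda$.

Let $\lambda'=K^{1/p}\lambda$. After rescaling $10B^i$ to the unit ball, the hypotheses of Lemma \ref{lem:local} hold with $\lambda'/(10R(z_i))\le\epsilon$ in place of $\lambda$. Thus
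\[
\int_{10B^i}(\rho-C_2\lambda')_+^p\le C\tau\lambda'^p|B^i| .
\]
Let $z\in U_{A\lambda}\cap5B^i$, and let $r$ satisfy $\fint_{B_r(z)}\rho^p>(A\lambda)^p$. Then $r<5R(z_i)$, since otherwise the average over $B_{2r}(z_i)$ would exceed $K\lambda^p$. So $B_r(z)\subset10B^i$. By Minkowski's inequality and the choice of $A$, we have $\fint_{B_r(z)}(\rho-C_2\lambda')_+^p\ge\lambda'^p$. The weak maximal inequality now gives $|U_{A\lambda}\cap5B^i|\le C\tau|B^i|$. Summing over $i$,
\[
|U_{A\lambda}\cap B_L|\le C\tau|U_\lambda\cap B_{2L}|+|N_\lambda\cap B_L| .
\]
Divide by $|B_L|$ and let $L\to\infty$ to obtain \eqref{eq:goodlambda}.

Choose $\tau$ such that $C\tau A^q\le\frac12$, and let $\lambda_k=A^k\lambda_0$. Applying \eqref{eq:goodlambda} to partial sums, we get
\[
\sum_{k\ge0}\lambda_k^q\,\IP(0\in U_{\lambda_k})\le2\lambda_0^q+2A^q\sum_{k\ge0}\lambda_k^q\,\IP\big(\cM g(0)>(\epsilon\lambda_k)^p\big)\le2\lambda_0^q+C\|e\|_q^q .
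\]
The last step uses the maximal inequality in $L^{q/p}$, and $C$ now depends on $q$ as well. Since $\{\rho>\lambda_k/\epsilon\}\subset U_{\lambda_k}$, it follows that $\|\rho(0)\|_q\le C(\lambda_0+\|e\|_q)$. By (a) and \eqref{eq:rho}, $\|D\|_q\le C(\|D\|_p+\|X\|_q+\|Y\|_q)$. Taking the infimum over the two couplings finishes the proof.
\end{proof}

\subsection{Matchings in the cube}

\begin{cor}\label{cor:cube}
Let $1<p<q<\infty$ and $N\ge2$. Let $X_1,\dots,X_N,Y_1,\dots,Y_N$ be independent uniform points in $[0,1]^d$, and let the permutation $\varsigma$ minimize $\sum_i|X_i-Y_{\varsigma(i)}|^p$. Then
\[
\IE\Big[\frac1N\sum_{i=1}^N|X_i-Y_{\varsigma(i)}|^q\Big]\le C(d,p,q)\begin{cases}N^{-q/d},&d\ge3,\\ (\log N/N)^{q/2},&d=2.\end{cases}
\]
\end{cor}

\begin{proof}
Fix the points, and let $\mu_N,\nu_N$ be the two empirical measures. Reflect their optimal coupling as in Remark \ref{rem:cube}, and shift it by a uniform point of $[0,2)^d$. The result is an ergodic, cyclically monotone coupling of two random measures of unit intensity. By Theorem \ref{thm:p} and optimality,
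\[
\Big(\frac1N\sum_i|X_i-Y_{\varsigma(i)}|^q\Big)^{1/q}\le C\big(\mathrm{Wass}_q(\mu_N,\Leb)+\mathrm{Wass}_q(\nu_N,\Leb)\big).
\]
The $q$-th moments of the two distances on the right are known to be of the stated order, see \cite{AKT84,TY93} for $d=2$ and \cite{GT21} for $d\ge3$.
\end{proof}

\end{document}
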